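# The Máté–Nevai–Totik theorem without Szegő's condition, and a local eigenvalue law for discrete symplectic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** For discrete symplectic and Hamiltonian systems we prove that the spectral density, multiplied by the squared norm of the generalized eigenfunctions on $[0,L]$, gives the local density of the eigenvalues on $[0,L]$. This holds at almost every point where the absolutely continuous spectrum has full multiplicity. It is uniform from the scale of the eigenvalue spacing up to a scale independent of $L$, and it needs no bounds on the coefficients.

The result is new already for orthogonal polynomials. It removes the Szegő condition from the almost everywhere theorems of Máté–Nevai–Totik and Totik, and ergodicity from the theorem of Avila–Last–Simon. It also shows that the Schrödinger conjecture, which is false pointwise, is true in Cesàro mean. Full multiplicity cannot be dropped.

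## 1. Introduction

Let $J=\begin{pmatrix}0&\mathbf 1\\-\mathbf 1&0\end{pmatrix}$, with $d\times d$ blocks. Zemánek [Z] studies the discrete symplectic system
$$y_k=(S_k-zJ\Psi_kS_k)\,y_{k+1},\qquad S_k^*JS_k=J,\quad \Psi_k\ge0,\quad \Psi_kJ\Psi_k=0. \tag{1.1}$$
He proves an eigenfunction expansion on finite intervals, where the spectral function is built from the eigenvalues and normalized eigenfunctions. On the half-line he obtains a limiting spectral function by compactness. We ask whether the relation between spectral function, eigenvalues and norms of solutions survives *pointwise* in this limit.

For Jacobi matrices this is a classical problem. Let $\mu=w\,dx+\mu_s$ be a probability measure with compact infinite support. Let $p_k$ be its orthonormal polynomials and $K_n(x)=\sum_{k<n}p_k(x)^2$. If the normalized zero counting measures of $p_n$ converge weakly to a measure $\nu$, called the density of states, one expects
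$$\frac1n\,w(x)K_n(x)\to\nu'(x)\qquad\text{for a.e. }x\text{ with }w(x)>0. \tag{1.2}$$
Avila, Last and Simon formulate this expectation in [ALS, (1.19)]. Throughout, "a.e." refers to Lebesgue measure.

### 1.1. Previous results

* Máté and Nevai [MN] proved $K_n(x)=O(n)$ a.e. under a Szegő condition, that is, integrability of $\log w$.
* Máté, Nevai and Totik [MNT] proved (1.2) under a Szegő condition, on the circle and on an interval. Totik [T] proved it for measures that are regular in the sense of [ST], on intervals where $\log w$ is integrable. See [Fi] for arcs and [E] for a continuum analogue under local hypotheses.
* Avila, Last and Simon [ALS] proved (1.2) for almost every member of an ergodic family.
* For general measures, Simon [S2] proved the weak version $n^{-1}K_n\,d\mu\to d\nu$.
* For Schrödinger operators, Last and Simon [LS] showed that the transfer matrices satisfy $\liminf n^{-1}\sum_{k\le n}\|T_k(x)\|^2<\infty$ a.e. on $\{w>0\}$. The Schrödinger conjecture, that $\sup_k\|T_k(x)\|<\infty$ a.e. there, was disproved by Avila [Av].
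* Eichinger, Lukić and Simanek [ELS] proved sine-kernel universality and equal spacing of zeros a.e. on $\{w>0\}$, at the microscopic scale $1/(wK_n)$. Their theorem does not determine that scale. See [BN, §1.3] for a 2026 account of this issue.

To my knowledge, both (1.2) and the bound $K_n(x)=O(n)$ a.e. were open even for general weights positive a.e. on $[-1,1]$.

### 1.2. Setting

We work with a canonical system
$$\partial_sY(s,z)=zJH(s)Y(s,z),\qquad Y(0,z)=\mathbf 1, \tag{1.3}$$
where $H\ge0$ is a locally integrable $2d\times2d$ matrix function on $[0,\infty)$ with $\operatorname{tr}JH=0$. Section 2 shows that this includes every system (1.1), block Jacobi matrices, Schrödinger operators and orthogonal polynomials on the circle.

Let $P$ consist of the last $d$ columns of $Y$. For real $x$ put
$$\mathcal G_L(x)=\int_0^LY(s,x)^*HY(s,x)\,ds,\qquad K_L(x)=\int_0^LP(s,x)^*HP(s,x)\,ds.$$
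Call $L$ *admissible* if $K_L(x)>0$. This is the weak Atkinson condition of [Z]. It does not depend on $x$, because a solution annihilated by $H$ is constant.

A *boundary condition* at $L$ is a $d$-dimensional subspace $\mathcal L\subset\mathbb C^{2d}$ on which the form $y^*Jy$ vanishes. The eigenvalue counting measure $\mathcal N_L$ gives $t\in\mathbb R$ the mass $\dim\{\xi:P(L,t)\xi\in\mathcal L\}$.

A *Weyl function* is a holomorphic $M:\mathbb C_+\to\mathbb C^{d\times d}$ such that $\mathcal X=Y\binom{\mathbf 1}{M}$ satisfies
$$\operatorname{Im}z\int_0^\infty\mathcal X(s,z)^*H\mathcal X(s,z)\,ds\le\operatorname{Im}M(z). \tag{1.4}$$
Fix any Weyl function; no limit point assumption is made. It has nontangential limits $M(x)$ a.e., and $w(x)=\pi^{-1}\operatorname{Im}M(x)$ is the density of its spectral function. Put
$$\Sigma=\{x: M(x)\text{ exists and }w(x)\text{ is positive definite}\},\qquad \rho_L(x)=\operatorname{tr}\big(w(x)K_L(x)\big).$$
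For $d=1$, $\Sigma$ is the whole essential support of the absolutely continuous spectrum.

### 1.3. New results

**Theorem 1 (local law).** *For a.e. $x\in\Sigma$ the following hold.*

*(a) For every $\eta>0$ there is $\delta>0$ such that*
$$\big|\,\mathcal N_L(I)-\rho_L(x)|I|\,\big|\le\eta\,\rho_L(x)|I|+2d \tag{1.5}$$
*for every admissible $L$, every boundary condition at $L$, and every interval $I\ni x$ with $0<|I|\le\delta$.*

*(b) $\|\mathcal G_L(x)\|\le C(x)(1+\rho_L(x))$ for every admissible $L$.*

The point is that $\delta$ does not depend on $L$. For $d=1$, the results of [ELS] cover intervals of length $O(1/\rho_L(x))$.

**Theorem 2.** *(a) For every system (1.1) satisfying the weak Atkinson condition, and for a.e. $x\in\Sigma$, every solution with $z=x$ satisfies*
$$\sup_{n\ge1}\frac1n\sum_{k<n}y_k^*\Psi_ky_k<\infty.$$
*Likewise, if $V\in L^1_{\rm loc}[0,\infty)$ is real and bounded below, then for a.e. $x\in\Sigma$ every solution of $-u''+Vu=xu$ satisfies $\sup_{L\ge1}L^{-1}\int_0^L|u|^2<\infty$.*

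*(b) For any system (1.3), let $L_k$ be admissible and $\ell_k\to\infty$. If $\mathcal N_{L_k}/\ell_k$ converges vaguely to a locally finite measure $\nu$, then $\rho_{L_k}(x)/\ell_k\to\nu'(x)$ for a.e. $x\in\Sigma$.*

In particular, for every discrete Schrödinger operator the $\liminf$ in the Last–Simon theorem can be replaced by $\sup$.

**Corollary 3.** *Let $\mu=w\,dx+\mu_s$ be any probability measure on $\mathbb R$ with compact infinite support.*

*(a) $K_n(x)=O(n)$ a.e. on $\{w>0\}$. For $f\in L^2(\mu)$, the partial sums $s_k=\sum_{i<k}\langle f,p_i\rangle p_i$ satisfy*
$$\frac1n\sum_{k=1}^n|s_k(x)-f(x)|\to0\qquad\text{a.e. on }\{w>0\}.$$

*(b) If the density of states $\nu$ exists, then (1.2) holds. Moreover, a.e. on $\{w>0\}$ the zeros $x_i^{(n)}$ of $p_n$, numbered from $x$, satisfy $n(x_{i+1}^{(n)}-x_i^{(n)})\to1/\nu'(x)$ for each fixed $i$.*

*(c) Suppose $\mu$ is regular and its support has positive capacity and equilibrium measure $\omega$. Then $n/K_n(x)\to w(x)/\omega'(x)$ a.e. on the support. In particular, if the support is $[-1,1]$ and $w>0$ a.e. there, then*
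$$\frac n{K_n(x)}\to\pi\sqrt{1-x^2}\,w(x)\qquad\text{a.e. on }[-1,1].$$

**Corollary 4.** *Let $\mu=w_{\mathbb T}\,dx/2\pi+\mu_s$ be a probability measure on the unit circle, with orthonormal polynomials $\varphi_n=\kappa_n\zeta^n+\cdots$. If $\kappa_n^{1/n}\to1$, in particular if $w_{\mathbb T}>0$ a.e., then*
$$n\Big/\sum_{k<n}|\varphi_k(e^{ix})|^2\to w_{\mathbb T}(x)\qquad\text{a.e.}$$

**Proposition 5.** *There is a bounded block Jacobi matrix with $d=2$ whose spectral density has rank one on $(0,1)$, and for which $\limsup_n\rho_n(x)/n=\infty$ at every $x\in(0,1)$. Thus $\Sigma$ cannot be replaced by $\{w\ne0\}$ in Theorem 1(a) or Theorem 2(a).*

**Method.** An exact identity, (4.5), writes the squared norm of the solutions at $x$ as a logarithmic integral over all energies $t$. We show that energies near $x$ contribute a negligible fraction of this integral.

* In the microscopic range this follows from a rigidity property of scaling limits (Lemma 10). The idea of rescaling the system at $x$ is taken from [ELS].
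* In the intermediate range, Proposition 7 replaces the Szegő condition. It is an estimate in a slit domain, in the tradition of [K, Ch. VIII].

## 2. Reduction to canonical systems

Put $\mathcal J=-iJ$, a Hermitian involution. From (1.3),
$$\partial_s\big[Y(s,\lambda)^*\mathcal JY(s,z)\big]=i(z-\bar\lambda)\,Y(s,\lambda)^*HY(s,z). \tag{2.1}$$
Thus $Y(s,t)$ is $\mathcal J$-unitary for real $t$. Also, (1.4) is equivalent to
$$\mathcal X(L,z)^*\mathcal J\mathcal X(L,z)\ge0\qquad(L>0,\ z\in\mathbb C_+). \tag{2.2}$$

**Discrete symplectic systems.** Equation (1.1) says $y_{k+1}=S_k^{-1}(\mathbf 1+zJ\Psi_k)y_k$. Let $\Phi_k(z)$ be a fundamental matrix with a constant $J$-unitary initial value, which encodes the boundary condition at $0$. On $[k,k+1)$ put $H=\Phi_k(0)^*\Psi_k\Phi_k(0)$.

Then $HJH=0$, so $\operatorname{tr}JH=0$ and $e^{zJH}=\mathbf 1+zJH$. It follows that $Y(k,z)=\Phi_k(0)^{-1}\Phi_k(z)$, and that $Y^*HY=\Phi_k(z)^*\Psi_k\Phi_k(z)$ on $[k,k+1)$. Hence norms and eigenvalue problems agree with those of [Z]. For admissible $n$ the eigenvalues are zeros of a nonzero determinant of degree at most $dn$ [Z, §2], so
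$$\mathcal N_n(\mathbb R)\le dn. \tag{2.3}$$

The finite-interval Weyl functions of [Z] satisfy (1.4) with equality on their own intervals, and they are bounded at $z=i$ [Z, §§2–3]. So they have locally uniform subsequential limits. Each limit satisfies (1.4), and its spectral function is a limiting spectral function in the sense of [Z].

**Block Jacobi matrices.** Let $\tau$ be a compactly supported positive $d\times d$ matrix measure with $\tau(\mathbb R)=\mathbf 1$. Assume $\int p\,d\tau\,p^*>0$ for every nonzero row polynomial $p$. Its orthonormal matrix polynomials satisfy
$$zp_k=a_{k+1}p_{k+1}+b_kp_k+a_k^*p_{k-1},$$
with bounded coefficients and invertible $a_k$. This is (1.1) with
$$\Psi_k=\begin{pmatrix}0&0\\0&\mathbf 1\end{pmatrix},\qquad S_k^{-1}=\begin{pmatrix}0&-a_{k+1}^*\\a_{k+1}^{-1}&-a_{k+1}^{-1}b_k\end{pmatrix},\qquad\Phi_0=\mathbf 1.$$
The lower block row of $\Phi_k$ is $(q_k,p_k)$, where $q_k$ are the polynomials of the second kind. Hence $K_n=\sum_{k<n}p_k^*p_k$.

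For $M(z)=\int(t-z)^{-1}d\tau$ we have $q_k+p_kM=\int p_k(t)(t-z)^{-1}d\tau$. So (1.4) is Bessel's inequality. For $d=1$, a suitable boundary condition makes $\mathcal N_n$ count the zeros of $p_n$.

**Differential systems.** For $y'=J(H_0+zH_1)y$ with $H_0=H_0^*$, $H_1\ge0$ and $\operatorname{tr}JH_1=0$, put $Y=\Phi(s,0)^{-1}\Phi(s,z)$ and $H=\Phi(s,0)^*H_1\Phi(s,0)$. The same substitution removes $z$-independent $J$-unitary jumps. The Schrödinger equation is the case $y=(-u',u)^\top$, $H_1=\operatorname{diag}(0,1)$.

**The unit circle.** We use standard facts from [S1]. Let $\alpha_k$ be the Verblunsky coefficients and $\zeta=e^{iz}$. In the orthonormal basis $2^{-1/2}(1,i)^\top$, $2^{-1/2}(-1,i)^\top$ we have $\mathcal J=\operatorname{diag}(1,-1)$. In this basis take $H_0=0$ and $H_1=\frac12\mathbf 1$, with the jump
$$(1-|\alpha_k|^2)^{-1/2}\begin{pmatrix}1&-\bar\alpha_k\\-\alpha_k&1\end{pmatrix}$$
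at $s=k+1$. Up to the factor $e^{-iz/2}$ per step, this is the Szegő recursion. The solution corresponding to $P$ equals $-i2^{-1/2}e^{-ikz/2}(\varphi_k,\varphi_k^*)^\top$ at $s=k$.

Let $M(z)=iF_\mu(\zeta)$, where $F_\mu$ is the Carathéodory function. By Geronimus' theorem, the solution corresponding to $\mathcal X$ is proportional to $(1,\zeta f_k)^\top$ at $s=k$, where $f_k$ is the $k$-th Schur iterate. This gives (2.2) at integers, hence (1.4). Here
$$\rho_n(x)=\frac{w_{\mathbb T}(x)}{2\pi}\sum_{k<n}|\varphi_k(e^{ix})|^2. \tag{2.4}$$
A suitable boundary condition makes $\mathcal N_n$ count the real $z$ with $\zeta\varphi_{n-1}(\zeta)=\varphi_{n-1}^*(\zeta)$.

## 3. An estimate for subharmonic functions

For a compact $S\subset\mathbb R$ of positive measure, with equilibrium measure $\omega_S$, put
$$g(z)=\int\log|z-t|\,d\omega_S(t)-\log\operatorname{cap}S.$$
This Green function is nonnegative, and it is positive and harmonic off $S$. It vanishes on $S$ outside a polar set, hence a.e. on $S$ [R].

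Let $E\subset\mathbb R$ be measurable. Call $x$ *good for $E$* if there are such a set $S$ and $r_0\in(0,1]$ with
$$|E\cap(y-r,y+r)|\ge\tfrac32r\quad(y\in S,\ 0<r\le r_0),\qquad\int_{\mathbb R}\frac{g(t)}{(t-x)^2}\,dt<\infty. \tag{3.1}$$

**Lemma 6.** *Almost every point of $E$ is good for $E$.*

*Proof.* Let $S_l$ be the set of $y\in[-l,l]$ satisfying the first condition with $r_0=1/l$. These sets are compact, and they cover almost all of $E$ by the density theorem.

Let $S=S_l$ have positive measure. At a.e. $x\in S$ we have $g(x)=0$, and by Fatou's theorem
$$\partial_yg(x+iy)=\int\frac{y\,d\omega_S(t)}{(t-x)^2+y^2}$$
is bounded for $y>0$. For such $x$, $g(x+iy)\le Cy$. Since $g$ is the Poisson integral of its values on $\mathbb R$, we get $\int g(t)((t-x)^2+y^2)^{-1}dt\le\pi C$. Let $y\downarrow0$. ∎

**Proposition 7.** *Let $x$ be good for $E$, with $S,r_0,g$ as in (3.1), and let $C_0\ge1$. There are $\beta\in(0,1)$ and $C<\infty$ with the following property. Let $R\ge1/r_0$, and let $U\ge0$ be continuous and subharmonic on $\mathbb C$. Suppose that*

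1. *$U(z)\le C_0R|z-x|$ for all $z$;*
2. *$U(t)\le C_0\log(2+R|t-x|)$ for all $t\in E$ outside a set of measure at most $C_0/R$.*

*Then for all $\Lambda\ge1$ and $0<\delta\le r_0$,*
$$\frac1R\int_{\Lambda/R<|t-x|<\delta}\frac{U(t)\,dt}{(t-x)^2}\le C\Big(\Lambda^{\beta-1}+\delta+\int_{|t-x|<\delta}\frac{g(t)\,dt}{(t-x)^2}\Big). \tag{3.2}$$

*Proof.* Take $x=0$.

*Step 1: a sublinear bound at every point of $S$.* We claim that
$$U(y)\le C(1+R|y|)^\beta\qquad(y\in S,\ |y|\le r_0). \tag{3.3}$$

Let $v\ge0$ be continuous and subharmonic, and let $m(a)$ be its maximum on $\overline B(y,a)$. Suppose $v$ vanishes on a subset of $(y-a,y+a)$ of measure at least $a$. In the upper half of $B(y,4a)$, this subset has harmonic measure at least an absolute constant $c_1>0$ at each point of $B'=B(y+ia,a/2)$. So $v\le(1-c_1)m(4a)$ on $B'$.

For $|z-y|\le a$ we have $B'\subset B(z,3a)\subset B(y,4a)$. Averaging over $B(z,3a)$ gives
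$$m(a)\le(1-c_1/36)\,m(4a)=4^{\beta-1}m(4a), \tag{3.4}$$
where the equality defines $\beta\in(0,1)$.

Now put $r=|y|$ and $h=2C_0/R$. If $r<h$, then (3.3) follows from hypothesis 1. Otherwise take
$$v=\big(U-C_0\log(2+2Rr)\big)^+.$$
For $h\le a\le r$, hypothesis 2 and (3.1) show that $v$ vanishes on a subset of $(y-a,y+a)$ of measure at least $\frac32a-C_0/R\ge a$. Also $m(r)\le2C_0Rr$. Iterating (3.4) down to scale $h$ gives
$$v(y)\le(4h/r)^{1-\beta}\,2C_0Rr\le C(Rr)^\beta.$$
This proves (3.3).

*Step 2: barriers.* The function $g$ is symmetric about $\mathbb R$, and positive and harmonic in $\mathbb C_+$. By the Herglotz representation, $g(z)\ge c|\operatorname{Im}z|$ for $|z|\le1$, with some $c>0$. For $0<r\le r_0$ define
$$b_r(z)=\min\Big\{1,\ \frac{\operatorname{Re}(z^2)}{r^2}+\frac{2g(z)}{cr}\Big\}\quad(|z|<r),\qquad b_r(z)=1\quad(|z|\ge r).$$
For $|z|\le r$ the second entry of the minimum is at least $|z|^2/r^2$. Hence $b_r$ is superharmonic on $\mathbb C\setminus S$, and
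$$\min\{1,|z|^2/r^2\}\le b_r(z)\le1. \tag{3.5}$$

Let $r_i=2^{-i}r_0$, and let $n\ge0$ be the largest index with $r_n\ge1/R$. Put
$$\mathcal B=C_1\Big(1+R\,b_{r_0}+\sum_{i=1}^n(Rr_i)^\beta b_{r_i}\Big).$$
Let $\mathcal B_0\le\mathcal B$ be the continuous function obtained by using the lower bounds in (3.5). For $C_1$ large, independently of $R$ and $U$, we have $U\le\mathcal B_0$:

* on $|z|=r_0$ and on $|z|\le r_n$, by hypothesis 1;
* at $y\in S$ with $r_i\le|y|\le2r_i$ and $1\le i\le n$, by (3.3).

The maximum principle in $B(0,r_0)\setminus S$ now gives $U\le\mathcal B$ throughout $B(0,r_0)$.

*Step 3: integration.* Let $Z=\{t:\Lambda/R<|t|<\delta\}$. We have $\int_Zt^{-2}dt\le2R/\Lambda$. By (3.1),
$$\int_{\mathbb R}\frac{b_r(t)}{t^2}\,dt\le\frac4r+\frac2{cr}\int_{\mathbb R}\frac{g(t)}{t^2}\,dt\le\frac Cr.$$
Summing two geometric series,
$$\frac1R\sum_{i=1}^n(Rr_i)^\beta\int_Z\frac{b_{r_i}(t)}{t^2}\,dt\le C\sum_i(Rr_i)^\beta\min\Big\{\frac1\Lambda,\frac1{Rr_i}\Big\}\le C\Lambda^{\beta-1}.$$
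Finally, $\int_Zb_{r_0}t^{-2}dt\le C\big(\delta+\int_{|t|<\delta}g\,t^{-2}dt\big)$. Integrating $U\le\mathcal B$ gives (3.2). ∎

## 4. Proof of Theorem 1

The sets
$$E_l=\{t\in\Sigma:\|M(t)\|\le l,\ \operatorname{Im}M(t)\ge l^{-1}\mathbf 1\}$$
exhaust $\Sigma$. By Lemma 6, a.e. $x\in\Sigma$ is good for some $E=E_l$. Fix such $x$ and $E$. Constants may depend on $M,x,E,d$, but not on the admissible length $L$ or on the boundary condition.

### 4.1. Normalization at $x$

Put $m=M(x)$, $W=2\operatorname{Im}m=2\pi w(x)$, $j=\operatorname{diag}(\mathbf 1,-\mathbf 1)$ and
$$Q=\begin{pmatrix}W^{-1/2}&W^{-1/2}\\mW^{-1/2}&m^*W^{-1/2}\end{pmatrix}.$$
Then $Q^*\mathcal JQ=j$. Define
$$T(s,z)=Q^{-1}Y(s,x)^{-1}Y(s,z)Q,\qquad\widetilde H(s)=Q^*Y(s,x)^*H(s)Y(s,x)Q.$$
We have $\partial_sT=i(z-x)j\widetilde HT$, $T(0,z)=\mathbf 1$ and $\operatorname{tr}j\widetilde H=0$. So $\det T=1$, and (2.1) holds with $(T,j,\widetilde H)$ in place of $(Y,\mathcal J,H)$. Write
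$$T(z)=T(L,z)=\begin{pmatrix}A&B\\C&D\end{pmatrix},\qquad\Gamma(t)=\int_0^LT(s,t)^*\widetilde HT(s,t)\,ds=Q^*\mathcal G_L(t)Q.$$

For real $t$ we have $T^*jT=TjT^*=j$. Therefore
$$A^*A-C^*C=AA^*-BB^*=DD^*-CC^*=\mathbf 1,\qquad\det A=\overline{\det D}. \tag{4.1}$$
The last identity is Jacobi's formula for the upper left minor of $T^{-1}=jT^*j$. In particular, $\|A^{-1}B\|<1$ and $\|D^{-1}C\|<1$ on $\mathbb R$. The Lagrange identity (2.1) and $\operatorname{tr}j\widetilde H=0$ also give
$$T'(t)=iT(t)j\Gamma(t),\qquad\operatorname{tr}\Gamma_{11}(t)=\operatorname{tr}\Gamma_{22}(t). \tag{4.2}$$

Define
$$R=R_L=\operatorname{tr}\Gamma_{11}(x)=\operatorname{tr}\Gamma_{22}(x)>0.$$
Since $Q\binom{\mathbf 1}{-\mathbf 1}=\binom0{iW^{1/2}}$,
$$(\mathbf 1,-\mathbf 1)\,\Gamma(t)\binom{\mathbf 1}{-\mathbf 1}=W^{1/2}K_L(t)W^{1/2}. \tag{4.3}$$
Taking traces at $t=x$,
$$\pi\rho_L(x)=R-\operatorname{Re}\operatorname{tr}\Gamma_{21}(x)\le2R. \tag{4.4}$$

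### 4.2. A sum rule and the eigenvalue count

For $\operatorname{Im}z\ge0$ we have $T^*jT\le j$, hence $D^*D\ge\mathbf 1$. So
$$u(z)=\log|\det D(z)|$$
is harmonic near $\overline{\mathbb C_+}$ and nonnegative on it, and $u(x)=0$. By (4.2), for real $t$,
$$\partial_yu(t)=\operatorname{tr}\Gamma_{22}(t)-\operatorname{Re}\operatorname{tr}\big(D^{-1}C\,\Gamma_{12}(t)\big).$$
This equals $R$ at $t=x$. It is nonnegative everywhere, because the trace norm of $\Gamma_{12}$ is at most $(\operatorname{tr}\Gamma_{11}\operatorname{tr}\Gamma_{22})^{1/2}=\operatorname{tr}\Gamma_{22}$.

Use the Herglotz representation of $u$, and let $y\downarrow0$ in $u(x+iy)/y$. For some $\kappa\ge0$ we obtain
$$\frac{u(z)}{\operatorname{Im}z}=\kappa+\frac1\pi\int_{\mathbb R}\frac{u(t)\,dt}{|t-z|^2},\qquad R=\kappa+\frac1\pi\int_{\mathbb R}\frac{u(t)\,dt}{(t-x)^2}. \tag{4.5}$$

Let $\Theta$ be the positive measure $\partial_yu(t)\,dt$ on $\mathbb R$, and put $U(t+iy)=u(t+i|y|)$. Then $\Delta U=2\Theta$, so $U$ is subharmonic on $\mathbb C$. Moreover,
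$$U(z)\le60R|z-x|. \tag{4.6}$$
To see this, note that (4.5) gives $u(x+iy)\le Ry$. Let $r=|z-x|$. For $0<y<2r$, the Herglotz representation of $u(\cdot+iy)$ gives
$$\int_{|t-x|<2r}u(t+iy)\,dt\le5\pi r\,u(x+i(y+r))\le15\pi Rr^2.$$
Integrate in $y$ and use the sub-mean value inequality on $B(z,r)$.

The next lemma uses the matrix Prüfer method of Atkinson [At, Ch. 10].

**Lemma 8.** *For every bounded interval $I$, $|\mathcal N_L(I)-\Theta(I)/\pi|\le2d$.*

*Proof.* The subspace $Q^{-1}Y(L,x)^{-1}\mathcal L$ is $j$-neutral, so it equals $\{(O\xi,\xi)\}$ for a unitary $O$. Put
$$Z=\binom{Z_1}{Z_2}=T(t)\binom{\mathbf 1}{-\mathbf 1}=\binom{A-B}{C-D},\qquad\Omega=Z_1Z_2^{-1}.$$
Then $\Omega(t)$ is unitary, and $\mathcal N_L(\{t\})=\dim\ker(O^*\Omega(t)-\mathbf 1)$. By (4.2) and (4.3),
$$Z_2^*(-i\Omega^*\Omega')Z_2=-iZ^*jZ'=W^{1/2}K_L(t)W^{1/2}>0.$$
Hence the $d$ eigenvalues of $O^*\Omega(t)$ move strictly counterclockwise. So $\mathcal N_L(I)$ differs by at most $d$ from the increment of $(2\pi)^{-1}\arg\det\Omega$ over $I$. Now
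$$\det\Omega=(-1)^d\,\frac{\det A}{\det D}\cdot\frac{\det(\mathbf 1-A^{-1}B)}{\det(\mathbf 1-D^{-1}C)}.$$
By (4.1) and the Cauchy–Riemann equations, the argument of $\det A/\det D$ increases by $2\Theta(I)$. Each of the other two determinants has a continuous argument with values in $(-\pi d/2,\pi d/2)$. Together they change the increment by at most $2\pi d$. ∎

### 4.3. Using the Weyl function

Write $Q^{-1}\binom{\mathbf 1}{M}=\binom{N_1}{N_2}$, so that
$$N_1=-iW^{-1/2}(M-m^*),\qquad N_2=iW^{-1/2}(M-m).$$
The matrix $N_1$ is invertible because $\operatorname{Im}(M-m^*)>0$. The function $\sigma=N_2N_1^{-1}$ does not depend on $L$, and
$$\mathbf 1-\sigma^*\sigma=2(N_1^{-1})^*(\operatorname{Im}M)N_1^{-1}\ge0.$$
Consequently
$$\sigma(z)\to0\ \text{ as }z\to x\text{ nontangentially},\qquad q:=\sup_{t\in E}\|\sigma(t)\|<1. \tag{4.7}$$

Give the Hardy space $H^2(\mathbb C_+)$ the squared norm $\frac1{2\pi}\int_{\mathbb R}\|F\|_2^2$, where $\|\cdot\|_2$ is the Hilbert–Schmidt norm. Its reproducing kernel is $k(z,\lambda)=i/(z-\bar\lambda)$.

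**Lemma 9.** *Let $a=A+B\sigma$ and $F(z)=\dfrac{a(z)-\mathbf 1}{i(z-x)}$. Then $F\in H^2$ and $\|F\|_{H^2}^2\le R$. Moreover, $U$ satisfies hypotheses 1 and 2 of Proposition 7, with $C_0$ independent of $L$.*

*Proof.* Put $\psi(s,z)=T(s,z)\binom{\mathbf 1}{\sigma(z)}$, and write $\psi(L,z)=\binom ac$. By (2.2), $a^*a\ge c^*c$. Since $\psi(L,z)$ has rank $d$, the matrix $a$ is invertible, and $\chi=ca^{-1}$ is holomorphic and contractive.

The Lagrange identity gives
$$\int_0^L\psi(s,\lambda)^*\widetilde H\psi(s,z)\,ds=k(z,\lambda)\Big[\mathbf 1-\sigma(\lambda)^*\sigma(z)-a(\lambda)^*\big(\mathbf 1-\chi(\lambda)^*\chi(z)\big)a(z)\Big].$$
Both subtracted terms, multiplied by $k$, are positive kernels. For the second one this is the Pick kernel of $\chi$.

The differential equation gives $F(z)=(\mathbf 1,0)\int_0^L\widetilde H\psi(s,z)\,ds$. Let $F_l$ be its $l$-th row, and let $\gamma_l$ be the $l$-th diagonal entry of $\Gamma(x)=\int_0^L\widetilde H$. For finitely many $z_p\in\mathbb C_+$ and $\xi_p\in\mathbb C^d$, Cauchy–Schwarz yields
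$$\Big|\sum_pF_l(z_p)\xi_p\Big|^2\le\gamma_l\sum_{p,p'}k(z_p,z_{p'})\,\xi_{p'}^*\xi_p.$$
By the Riesz representation theorem, $F_l\in H^2$ with squared norm at most $\gamma_l$. Summing over $l\le d$ proves the first claim.

By Chebyshev's inequality, $\|F(t)\|\le R$ outside a set of measure at most $2\pi/R$. For a.e. $t\in E$ outside this set, use $a=A(\mathbf 1+A^{-1}B\sigma)$, (4.1) and (4.7) to get
$$U(t)=\log|\det A(t)|\le d\log\frac{\|a(t)\|}{1-q}\le d\log\frac{1+R|t-x|}{1-q}.$$
This is hypothesis 2. Hypothesis 1 is (4.6). ∎

**Lemma 10.** *Along any sequence of lengths with $R\to\infty$, we have $\Gamma_{21}(x)/R\to0$, and for each fixed $\Lambda$,*
$$\frac1R\int_{|t-x|\le\Lambda/R}\frac{u(t)\,dt}{(t-x)^2}\to0. \tag{4.8}$$

*Proof.* Gronwall's inequality gives $\|T(x+\zeta/R)\|\le e^{2|\zeta|}$. So these entire functions of $\zeta$ form a normal family. Let $T_\infty$, with blocks $A_\infty,\dots,D_\infty$, be any subsequential limit. We show that $C_\infty=0$.

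By Lemma 9, the functions $R^{-1}F(x+\zeta/R)$ lie in the unit ball of $H^2$. By (4.7), along the subsequence they converge pointwise in $\mathbb C_+$ to the entire function
$$F_\infty(\zeta)=\frac{A_\infty(\zeta)-\mathbf 1}{i\zeta}.$$
Hence $F_\infty\in H^2$ and $\int_{\mathbb R}\|F_\infty\|_2^2\le2\pi$.

Put $f=\operatorname{tr}F_\infty$. By (4.2) and the definition of $R$, $f(0)=1$. Therefore $\zeta^{-1}\big(f(\zeta)-(1-i\zeta)^{-1}\big)$ belongs to $H^1$ and has integral zero over $\mathbb R$. Taking imaginary parts,
$$\int_{\mathbb R}\frac{\operatorname{Im}f(\xi)}\xi\,d\xi=\int_{\mathbb R}\frac{d\xi}{1+\xi^2}=\pi.$$
On $\mathbb R$ we have $C_\infty^*C_\infty=A_\infty^*A_\infty-\mathbf 1$ and $A_\infty=\mathbf 1+i\xi F_\infty$. It follows that
$$\int_{\mathbb R}\frac{\|C_\infty(\xi)\|_2^2}{\xi^2}\,d\xi=\int_{\mathbb R}\|F_\infty\|_2^2\,d\xi-2\int_{\mathbb R}\frac{\operatorname{Im}f(\xi)}\xi\,d\xi\le0.$$
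So $C_\infty=0$.

Since $C(x)=0$, the entire functions $C(x+\zeta/R)/\zeta$ tend to $0$ locally uniformly along the whole sequence. Their value at $\zeta=0$ is $-i\Gamma_{21}(x)/R$, which proves the first claim. On $\mathbb R$ we have $u=\frac12\log\det(\mathbf 1+CC^*)\le\frac12\|C\|_2^2$. The substitution $t=x+\xi/R$ now gives (4.8). ∎

### 4.4. Conclusion

By (4.4) and Lemma 10,
$$\pi\rho_L(x)/R_L\to1\qquad\text{whenever }R_L\to\infty. \tag{4.9}$$
Hence $R_L\le\mathrm{const}\cdot(1+\rho_L(x))$. Since $\|\mathcal G_L(x)\|\le2\|Q^{-1}\|^2R_L$, part (b) follows.

Suppose (a) fails for some $\eta$. Then (1.5) fails for a sequence of lengths $L_k$, boundary conditions, and intervals $I_k\ni x$ with $\varepsilon_k=|I_k|\to0$. Index the objects above by $k$. After passing to a subsequence, either $R_k$ is bounded or $R_k\to\infty$.

*Case 1: $R_k$ is bounded.* By (4.6), $U_k(x+\varepsilon_k\zeta)\to0$ locally uniformly. Taking Laplacians gives $\Theta_k(I_k)\to0$. By Lemma 8, the integer $\mathcal N_{L_k}(I_k)$ is eventually at most $2d$. By (4.4), $\rho_{L_k}(x)\varepsilon_k\to0$. So (1.5) holds for large $k$, a contradiction.

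*Case 2: $R_k\to\infty$.* Lemma 9 allows us to apply Proposition 7. Add (3.2) and (4.8), and let $k\to\infty$, then $\Lambda\to\infty$, then $\delta\to0$. This gives
$$\lim_{\delta\to0}\ \limsup_{k\to\infty}\ \frac1{R_k}\int_{|t-x|<\delta}\frac{u_k(t)\,dt}{(t-x)^2}=0. \tag{4.10}$$

Put $v_k(\zeta)=U_k(x+\varepsilon_k\zeta)/(R_k\varepsilon_k)$. For $\zeta\in\mathbb C_+$, subtracting the two identities in (4.5) gives
$$\frac{v_k(\zeta)}{\operatorname{Im}\zeta}-1=\int_{\mathbb R}\Big[\frac{(t-x)^2}{|t-x-\varepsilon_k\zeta|^2}-1\Big]\frac{u_k(t)\,dt}{\pi R_k(t-x)^2}.$$
The measure on the right has mass at most $1$. The bracket is bounded by a constant depending only on $\zeta$, and it tends to $0$ uniformly on $|t-x|\ge\delta$. By (4.10), the integral tends to $0$.

Thus $v_k\to|\operatorname{Im}\zeta|$ off the real line. By (4.6), $0\le v_k\le60|\zeta|$, so the convergence also holds in $L^1_{\rm loc}(\mathbb C)$. Hence the positive measures $\Delta v_k$ converge vaguely to $\Delta|\operatorname{Im}\zeta|$, which is twice Lebesgue measure on $\mathbb R$.

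The limit has no atoms, so the convergence is uniform over subintervals of $[-1,1]$. Applied to $(I_k-x)/\varepsilon_k$, this gives
$$\frac{\Theta_k(I_k)}{R_k\varepsilon_k}\to1.$$
By (4.9), $\Theta_k(I_k)/\pi=(1+o(1))\rho_{L_k}(x)|I_k|$. Lemma 8 now gives (1.5) for large $k$, again a contradiction. This proves Theorem 1. ∎

## 5. Proofs of the consequences

**Proof of Theorem 2.** (a) Use (1.5) with $\eta=\frac12$ and one fixed interval $I\ni x$ of length $\delta$. This gives
$$\rho_L(x)\le\frac2\delta\big(\mathcal N_L(I)+2d\big).$$
In the discrete case $\mathcal N_n(I)\le dn$ by (2.3). In the Schrödinger case, comparison with a constant potential gives $\mathcal N_L(I)=O(L)$ for $L\ge1$. Now apply Theorem 1(b).

(b) Let $x$ satisfy Theorem 1 and be a point of differentiability of $\nu$. Fix $\eta\in(0,1)$. Let $I$ be centered at $x$, with $|I|\le\delta$ and $\nu(\partial I)=0$. Dividing (1.5) by $\ell_k$ gives
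$$\frac{\nu(I)}{(1+\eta)|I|}\le\liminf_k\frac{\rho_{L_k}(x)}{\ell_k}\le\limsup_k\frac{\rho_{L_k}(x)}{\ell_k}\le\frac{\nu(I)}{(1-\eta)|I|}.$$
Let $|I|\to0$ and then $\eta\to0$. ∎

**Proof of Corollary 3.** We use the classical one-sided bound [MNT], which needs no Szegő condition. If $\operatorname{supp}\mu\subset[a,b]$, then
$$\limsup_n\frac n{K_n(x)}\le\pi\sqrt{(x-a)(b-x)}\,w(x)\qquad\text{a.e. on }[a,b]. \tag{5.1}$$

(a) The bound on $K_n$ is Theorem 2(a). Summability follows by Freud's argument [Fr, Ch. IV], which we recall. For a.e. $x$,
$$\int_{|t-x|<h}|f(t)-f(x)|^2\,d\mu(t)=o(h).$$
Let $K_k(x,t)=\sum_{i<k}p_i(x)p_i(t)$. For $1\le k\le n$, split
$$s_k(x)-f(x)=\int K_k(x,t)\,(f(t)-f(x))\,d\mu(t)$$
at $|t-x|=1/n$. The inner part is at most $K_n(x)^{1/2}o(n^{-1/2})=o(1)$, uniformly in $k$.

By the Christoffel–Darboux formula, the outer part is $a_k(p_{k-1}(x)c_k-p_k(x)c_{k-1})$. Here $c_k$ are the Fourier coefficients of $(f(t)-f(x))/(t-x)$ restricted to $|t-x|\ge1/n$. Bessel's inequality and a dyadic decomposition give $\sum|c_k|^2=o(n)$. The $a_k$ are bounded, so by Cauchy–Schwarz the moduli of the outer parts sum to $O(\sqrt n)\,o(\sqrt n)=o(n)$.

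(b) Relation (1.2) is Theorem 2(b). By (5.1), $\nu'>0$ a.e. on $\{w>0\}$. By [ELS, §1], $w(x)K_n(x)(x_{i+1}^{(n)}-x_i^{(n)})\to1$ a.e. on this set. Combining these facts gives the spacing.

(c) For regular measures $\nu=\omega$ [ST, Ch. 3]. Also $\omega'>0$ a.e. on the support, since there $\omega$ dominates the equilibrium measure of $[a,b]$. Use (b) on $\{w>0\}$ and (5.1) on $\{w=0\}$. A measure on $[-1,1]$ with $w>0$ a.e. is regular by the Erdős–Turán criterion [ST, Ch. 4]. ∎

**Proof of Corollary 4.** Recall that $\kappa_n^{-2}=\prod_{k<n}(1-|\alpha_k|^2)$. If $w_{\mathbb T}>0$ a.e., then $\alpha_n\to0$ by Rakhmanov's theorem [S1], so $\kappa_n^{1/n}\to1$. In turn, $\kappa_n^{1/n}\to1$ implies $\sum_{k<n}|\alpha_k|=o(n)$.

The polynomial $\Pi_n=(\varphi_{n-1}^*-\zeta\varphi_{n-1})/\kappa_{n-1}$ has $n$ simple zeros, all on the circle, and $\Pi_n(0)=1$. In the disc,
$$|\Pi_n|\le2\prod_{k<n}(1+|\alpha_k|)=e^{o(n)}.$$
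By Harnack's inequality, $n^{-1}\log|\Pi_n|\to0$ locally uniformly in the disc. So every moment of nonzero order of the normalized zero counting measure tends to $0$. Hence $\mathcal N_n/n\to dx/2\pi$.

Theorem 2(b) and (2.4) give the claim on $\{w_{\mathbb T}>0\}$. On the remaining set it follows from the circle version of (5.1), namely $\limsup n/\sum_{k<n}|\varphi_k|^2\le w_{\mathbb T}$ a.e. [MNT]. ∎

## 6. Full multiplicity is necessary

**Proof of Proposition 5.** For real $f\in C[0,1]$ put
$$V_n(f)=\{p+qf:\deg p,\deg q<n\},\qquad k_n(x;f)=\sup\Big\{|v(x)|^2:v\in V_n(f),\ \int_0^1|v|^2\le1\Big\}.$$

Fix an interval $I\subset[0,1]$ with middle half $I'$, and an integer $N$. We claim that, with an absolute constant $c>0$, there is a dense open set of $f$ such that
$$k_n(\cdot\,;f)\ge cn/|I|\quad\text{on }I'\qquad\text{for some }n\ge N. \tag{6.1}$$

Let $f_0$ be any real polynomial, and take $m>\max(N,\deg f_0)$. By the classical bound for the Legendre Christoffel function, for each $x\in I'$ there is a polynomial $q_x$ of degree less than $m$ with
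$$q_x(x)=1,\qquad\int_I|q_x|^2\le C|I|/m.$$
These polynomials form a bounded set in a finite-dimensional space.

Choose a continuous $h_0$ with $0\le h_0\le1$, equal to $1$ on $I'$ and to $0$ off $I$. For all $h$ in a small uniform neighbourhood of $h_0$, and all $x\in I'$,
$$|h(x)q_x(x)|^2\ge\tfrac12,\qquad\int_0^1|hq_x|^2\le2C|I|/m.$$
If $f=f_0+\gamma h$ with $\gamma>0$, then $hq_x\in V_{2m}(f)$. So (6.1) holds with $n=2m$. These $f$ form an open set whose closure contains $f_0$. Polynomials are dense, so the claim follows.

The functions satisfying a nontrivial polynomial relation $p+qf=0$ form a meagre set. By Baire's theorem, some $f$ satisfies no such relation and satisfies (6.1) for all $N$ and all $I$ with rational endpoints. For this $f$, $\limsup k_n(x;f)/n=\infty$ at every $x\in(0,1)$.

Take $d\tau=\binom1f(1,f)\,dx$ on $[0,1]$, normalized by a constant congruence to have mass $\mathbf 1$. By Section 2 it defines a bounded block Jacobi matrix. Its density $w$ has rank one, and $\operatorname{tr}(wK_n)=k_n(\cdot\,;f)$. ∎
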